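# Non-spherical domains in $\mathbb C^n$ without logarithmic singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boutet de Monvel proved that the logarithmic coefficient of the Szegő kernel always has integral zero. We show that even the vanishing of the whole logarithmic term does not force the boundary of a bounded strictly pseudoconvex domain in $\mathbb C^n$, $n\ge3$, to be spherical. In $\mathbb C^3$ this holds for Fefferman's invariant measure, which disproves the Ramadanov conjecture for the invariant Szegő kernel of domains in Euclidean space. For every $n\ge6$ we also construct a bounded strictly pseudoconvex domain in $\mathbb C^n$ with nowhere spherical boundary whose Cheng–Yau solution is real-analytic up to the boundary.

## 1. Introduction

Let $\Omega\subset\mathbb C^n$ be a bounded strictly pseudoconvex domain with a smooth defining function $\rho$, positive inside. Let $\sigma$ be a smooth positive measure on $\partial\Omega$. The Hardy space is the closure in $L^2(\sigma)$ of the holomorphic functions that are continuous on $\overline\Omega$. If $(f_j)$ is an orthonormal basis, the Szegő kernel on the diagonal is $S=\sum|f_j|^2$. By [BSj],
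$$S=\varphi\,\rho^{-n}+\psi\log\rho,\qquad \varphi,\psi\in C^\infty(\overline\Omega).$$
We say that $S$ has *no logarithmic term* if $\psi$ vanishes to infinite order on $\partial\Omega$.

Fefferman [F] introduced the operator and the measure
$$J(u)=(-1)^n\det\begin{pmatrix}u&u_{\bar k}\\ u_j&u_{j\bar k}\end{pmatrix},\qquad d\sigma_F=J(\rho)^{1/(n+1)}\,\delta(\rho)\,dV .$$
Here $\delta(\rho)\,dV$ is surface measure divided by $|\nabla\rho|$. The kernel for $\sigma_F$ is the *invariant Szegő kernel*.

Cheng and Yau [CY] proved that there is a unique $u>0$ such that $J(u)=1$, $u|_{\partial\Omega}=0$, and $-\log u$ is the potential of a complete Kähler metric. In general $u$ also has logarithmic singularities [LM]. It is smooth on $\overline\Omega$ exactly when a local CR invariant vanishes [G], and then $\partial\Omega$ is called *obstruction flat*.

A hypersurface is *spherical* if it is locally CR equivalent to the sphere. Both the invariant Szegő kernel and $u$ are free of logarithms when $\partial\Omega$ is spherical. Hirachi [H1] showed that $\int_{\partial\Omega}\psi\,d\sigma$ is an invariant of $\Omega$, and hence a possible obstruction to the absence of the logarithm. Boutet de Monvel [B] proved that this invariant is always zero. That leaves the underlying questions.

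**Question 1.** If the Szegő kernel of $\Omega\subset\mathbb C^n$ has no logarithmic term, must $\partial\Omega$ be spherical?

**Question 2.** If the Cheng–Yau solution of $\Omega\subset\mathbb C^n$ is smooth on $\overline\Omega$, must $\partial\Omega$ be spherical?

A positive answer to Question 1 is the Szegő form of Ramadanov's conjecture [R]; see [LT, EZ, E]. Question 2 is discussed in the introduction of [CE].

### Previous results

- For $n=2$, Question 1 has a positive answer. See Hirachi–Komatsu–Nakazawa [HKN] for $\sigma_F$ and Takeuchi [T2] for arbitrary measures.
- For $n=2$, Question 2 has a positive answer under symmetry or approximate symmetry assumptions [E, CE]. For $n\ge3$, Hirachi has announced a positive answer near the ball (see [EXX2]). Graham [G] constructed non-spherical obstruction flat germs.
- Both questions have negative answers for domains in general complex manifolds. For Question 1 this is due to Engliš and Zhang [EZ]. Their examples were recently extended to circle bundles over compact locally homogeneous Kähler manifolds [EXX3]. For Question 2 see Takeuchi [T1] and Ebenfelt–Xiao–Xu [EXX2].
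- For the Bergman kernel, [EXX1] gives a counterexample in $\mathbb C^3$ whose boundary is not smooth.

The compact examples in the third item are Sasakian, and their natural fillings are singular or contain compact analytic sets. Hirachi [H2] singles out the Stein case as the problem left open by [EZ]. To my knowledge, neither question had a smooth counterexample in a Stein manifold, and in particular none in $\mathbb C^n$.

### New results

Call a hypersurface *nowhere spherical* if no nonempty open subset of it is spherical.

Let $n=3+m$ with $m\ge0$. For $(z,w)\in(\mathbb C^*)^3\times\mathbb C^m$ put $y_j=\log|z_j|^2$, $r=|y|$ and $\rho=\cos r-|w|^2$. Define
$$\Omega_n=\{r<\pi/2,\ \rho>0\},\qquad d\sigma_\gamma=e^{\gamma\cdot y}\,\frac{\sin r}{r}\,\frac{\delta(\rho)\,dV}{|z_1z_2z_3|^2}\quad(\gamma\in\mathbb R^3).$$

**Theorem A.** *For every $n\ge3$, $\Omega_n\subset\mathbb C^n$ is a bounded strictly pseudoconvex domain with real-analytic, nowhere spherical boundary. Its Szegő kernel for $\sigma_\gamma$ is*
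$$S=\frac{(n-1)!}{\pi^n}\,e^{-\gamma\cdot y}\,\frac{\sin r}{r}\,\rho^{-n}+E,$$
*with $E$ real-analytic near $\overline{\Omega}_n$. For $n=3$ and $\gamma=(\frac34,\frac34,\frac34)$, the measure $\sigma_\gamma$ is a constant multiple of $\sigma_F$.*

In particular, the invariant Szegő kernel of
$$\{z\in(\mathbb C^*)^3:\ (\log|z_1|)^2+(\log|z_2|)^2+(\log|z_3|)^2<\pi^2/16\}$$
has no logarithmic term. Together with [T2], Theorem A settles Question 1 for arbitrary measures in every dimension: the answer is yes for $n=2$ and no for $n\ge3$.

Assuming simple connectivity does not rescue the conjecture.

**Theorem B.** *For every $n\ge3$ there is a simply connected, bounded, strictly pseudoconvex domain in $\mathbb C^n$ with the following properties. Its boundary is real-analytic, nowhere spherical, and diffeomorphic to $S^3\times S^{2n-4}$. Its Szegő kernel for a suitable real-analytic positive measure has no logarithmic term. For $n=3$ the measure can be taken to be $\sigma_F$.*

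Question 2 also has a negative answer.

**Theorem C.** *For every $n\ge6$ there is a simply connected, bounded, strictly pseudoconvex domain in $\mathbb C^n$, with real-analytic and nowhere spherical boundary, whose Cheng–Yau solution extends real-analytically across the boundary.*

These theorems do not decide Ramadanov's original conjecture for the Bergman kernel. They also leave open Question 1 for $\sigma_F$ when $n\ge4$, and Question 2 when $n\le5$. None of our domains is contractible.

### Origin of the examples

On a homogeneous boundary with an invariant measure, $\psi|_{\partial\Omega}$ is constant, so Boutet de Monvel's theorem forces it to vanish. This suggests looking at tubes around spaces of constant curvature. In dimension three, radial harmonic analysis reduces to dimension one by a differential operator, as in Huygens' principle. This reduction removes the entire logarithmic term.

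The analogue of $\Omega_n$ with one variable $z$ is a spherical domain of Burns and Shnider [BS]. The analogue of $\Omega_3$ in $\mathbb C^2$ was used for another purpose in [ESZ].

For Theorem C we find a radius at which the tube around $S^5$ is obstruction flat. We then add variables by a special case of Calabi's construction [C] (compare [EXX2]), after which the domain embeds in Euclidean space.

## 2. Two identities

For an integer $\ell\ge0$ and $k\in\mathbb R$, let
$$I_\ell(k)=\int_{-\pi/2}^{\pi/2}e^{kt}\cos^\ell t\,dt .$$
This function is even and positive.

**Lemma 1.** *The function $1/I_\ell(k)$ is bounded by a polynomial in $|k|$ times $e^{-\pi|k|/2}$. For $|\operatorname{Re}t|<\pi/2$,*
$$\int_{\mathbb R}\frac{e^{kt}}{I_\ell(k)}\,dk=\frac{\ell+1}{\cos^{\ell+2}t}.\tag{1}$$

*Proof.* Direct integration and integration by parts give
$$I_0=\frac{2\sinh(\pi k/2)}{k},\qquad I_1=\frac{2\cosh(\pi k/2)}{k^2+1},\qquad (k^2+\ell^2)I_\ell=\ell(\ell-1)I_{\ell-2}\quad(\ell\ge2).$$
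The bound follows. We have the classical integrals
$$\int_{\mathbb R}\frac{k\,e^{kt}\,dk}{2\sinh(\pi k/2)}=\frac1{\cos^2t},\qquad \int_{\mathbb R}\frac{e^{kt}\,dk}{2\cosh(\pi k/2)}=\frac1{\cos t},$$
and the identity $(\partial_t^2+\ell^2)\cos^{-\ell}t=\ell(\ell+1)\cos^{-\ell-2}t$. These give (1) for $\ell=0,1$. The same identity and the recursion give the step from $\ell-2$ to $\ell$. ∎

We also use the multinomial series. For $w\in\mathbb C^m$ and $c\in\mathbb C$ with $|c|>|w|^2$,
$$\sum_{\beta\in\mathbb N^m}\frac{(|\beta|+n-1)!}{\beta!}\,\frac{|w^\beta|^2}{c^{|\beta|+n}}=\frac{(n-1)!}{(c-|w|^2)^n}.\tag{2}$$
Here $0\in\mathbb N$. For $m=0$ the sum has one term.

## 3. Proof of Theorem A

### 3.1. Geometry of the boundary

The closure of $\Omega_n$ is compact in $(\mathbb C^*)^3\times\mathbb C^m$, and $\rho$ is real-analytic near it. At a boundary point either $w\neq0$ or $r=\pi/2$, so $d\rho\ne0$. The boundary is diffeomorphic to $T^3\times S^{2n-4}$, and in particular is connected.

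Use local coordinates $Z_j=\log z_j$, so that $y=Z+\bar Z$. The complex Hessian of $-\rho$ has the following eigenvalues:

- $\cos r$ in the direction of $y$;
- $(\sin r)/r$ in the two orthogonal $Z$-directions;
- $1$ in the $w$-directions.

It degenerates only at $r=\pi/2$. There $w=0$, and the null direction is transverse to the complex tangent space. So $\Omega_n$ is strictly pseudoconvex.

We use two facts from [CM], valid for $n\ge3$. First, the Chern–Moser tensor vanishes on any spherical open set. Second, consider a hypersurface $\operatorname{Re}\zeta_n=P(\zeta',\bar\zeta')$, where $P(0)=0$, $P$ is even, and its $(1,1)$-part $L$ is positive definite. Then the Chern–Moser tensor at $0$ vanishes if and only if the $(2,2)$-part of $P$ is divisible by $L$. Indeed, pluriharmonic terms and terms of type $(3,1)$ and $(1,3)$ can be removed without changing the $(2,2)$-part, and the tensor is its trace-free part.

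Near $y=(0,0,\pi/2)$, $w=0$, the boundary is $|y|=\arccos|w|^2$. With $s=y_1^2+y_2^2$, this reads
$$\frac\pi2-y_3=|w|^2+\frac s\pi+\frac{2s|w|^2}{\pi^2}+\frac{s^2}{\pi^3}+(\text{terms of order}\ge6).$$
Put $Z'=(Z_1,Z_2)$, so that $s=2|Z'|^2+2\operatorname{Re}(Z_1^2+Z_2^2)$. On $w=0$, the $(1,1)$-part is $2|Z'|^2/\pi$ and the $(2,2)$-part is
$$\pi^{-3}\left(4|Z'|^4+2|Z_1^2+Z_2^2|^2\right).$$
The irreducible polynomial $Z_1\bar Z_1+Z_2\bar Z_2$ does not divide $(Z_1^2+Z_2^2)(\bar Z_1^2+\bar Z_2^2)$. So the Chern–Moser tensor is nonzero at this point. It is real-analytic and the boundary is connected, so it vanishes on no open set.

### 3.2. Norms of monomials

The monomials $z^\alpha w^\beta$, with $\alpha\in\mathbb Z^3$ and $\beta\in\mathbb N^m$, are orthogonal by torus invariance. They span a dense subspace of the Hardy space. Indeed, if a holomorphic function is continuous on $\overline\Omega_n$, the Fejér means of its Laurent series converge to it uniformly.

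Put $k=|\alpha+\gamma|$ and $\ell=|\beta|+m$. We claim that
$$\|z^\alpha w^\beta\|^2=2\pi^{n+1}\,\frac{\beta!}{\ell!}\,I_\ell(k).\tag{3}$$

Integration over $\arg z_j$ turns $dV(z_j)/|z_j|^2$ into $\pi\,dy_j$. The mean of $e^{(\alpha+\gamma)\cdot y}$ over $|y|=r$ is $\sinh(kr)/(kr)$. For $m\ge1$ and $t>0$,
$$\int_{\mathbb C^m}|w^\beta|^2\,\delta(t-|w|^2)\,dV=\frac{\pi^m\beta!}{(\ell-1)!}\,t^{\ell-1}.$$
Therefore
$$\|z^\alpha w^\beta\|^2=\frac{4\pi^{n+1}\beta!}{(\ell-1)!}\int_0^{\pi/2}\frac{\sinh kr}{k}\,\sin r\,\cos^{\ell-1}r\,dr=\frac{4\pi^{n+1}\beta!}{\ell!}\int_0^{\pi/2}\cosh(kr)\cos^\ell r\,dr,$$
which is (3). For $m=0$ we have $\delta(\rho)=\delta(r-\pi/2)$. The squared norm is then $4\pi^4\sinh(\pi k/2)/k=2\pi^4I_0(k)$, which is again (3). Values at $k=0$ are understood by continuity.

### 3.3. Summation of the kernel

For $\zeta\in\mathbb C^3$ write $\langle\zeta\rangle=\sqrt{\zeta_1^2+\zeta_2^2+\zeta_3^2}$. The functions $\cos\langle\zeta\rangle$ and $\sin\langle\zeta\rangle/\langle\zeta\rangle$ are entire.

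Let $\zeta=y+i\eta$ with $|y|\le\pi/2$, and write $\langle\zeta\rangle=p+is$. Then
$$p^2-s^2=|y|^2-|\eta|^2,\qquad p^2+s^2\le|y|^2+|\eta|^2,$$
so $|p|\le|y|$. Since $|\cos(p+is)|^2=\cos^2p+\sinh^2s$, we get
$$|\cos\langle y+i\eta\rangle|\ge\cos|y|,\quad\text{with equality only if }\eta=0.\tag{4}$$
Indeed, equality forces $s=0$ and $|p|=|y|$. The same relations show that $|s|=|\eta|+O(1)$ whenever $y$ stays bounded.

For $|\operatorname{Re}\zeta|<\pi/2$ we have
$$\int_{\mathbb R^3}\frac{e^{\xi\cdot\zeta}}{I_\ell(|\xi|)}\,d\xi=2\pi(\ell+1)(\ell+2)\,\frac{\sin\langle\zeta\rangle}{\langle\zeta\rangle\cos^{\ell+3}\langle\zeta\rangle}.\tag{5}$$
To see this, first take $\zeta$ real with $|\zeta|=r>0$. In polar coordinates the left side equals
$$\frac{2\pi}{r}\,\frac{d}{dr}\int_{\mathbb R}\frac{e^{kr}}{I_\ell(k)}\,dk,$$
and (1) applies. Both sides of (5) are holomorphic in the tube, by Lemma 1 and (4). So (5) holds throughout the tube.

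For $|y|<\pi/2$, the continuous function $\xi\mapsto e^{\xi\cdot y}/I_\ell(|\xi|)$ decays exponentially. By (5), so does its Fourier transform. Put $\zeta_\nu=y+2\pi i\nu$. Poisson summation gives
$$\sum_{\alpha\in\mathbb Z^3}\frac{e^{(\alpha+\gamma)\cdot y}}{I_\ell(|\alpha+\gamma|)}=2\pi(\ell+1)(\ell+2)\sum_{\nu\in\mathbb Z^3}e^{-2\pi i\nu\cdot\gamma}\frac{\sin\langle\zeta_\nu\rangle}{\langle\zeta_\nu\rangle\cos^{\ell+3}\langle\zeta_\nu\rangle}.$$
Insert this and (3) into $S=\sum|z^\alpha w^\beta|^2/\|z^\alpha w^\beta\|^2$. Since $\ell+3=|\beta|+n$, we can sum over $\beta$ using (2). The double series in $(\beta,\nu)$ converges absolutely, by (4) and the exponential growth of $|\cos\langle\zeta_\nu\rangle|$. We obtain the exact formula
$$S(z,w)=\frac{(n-1)!}{\pi^n}\,e^{-\gamma\cdot y}\sum_{\nu\in\mathbb Z^3}e^{-2\pi i\nu\cdot\gamma}\,\frac{\sin\langle\zeta_\nu\rangle}{\langle\zeta_\nu\rangle\,\big(\cos\langle\zeta_\nu\rangle-|w|^2\big)^n}.\tag{6}$$

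The term $\nu=0$ is the main term in Theorem A. Regard the other terms as functions of $y$ and $t=|w|^2$. By (4), each is holomorphic near the compact set
$$K=\{(y,t):|y|\le\pi/2,\ 0\le t\le\cos|y|\}.$$
On a fixed bounded complex neighbourhood of $K$, all terms with $|\nu|$ large are holomorphic and are $O(e^{-2\pi(n-1)|\nu|})$. So the sum over $\nu\ne0$ is holomorphic near $K$, and $E$ is real-analytic near $\overline\Omega_n$.

### 3.4. Fefferman's measure

The operator $J$ and the measure $\sigma_F$ make sense on any $n$-manifold with a holomorphic volume form $\Theta$: one uses coordinates in which $\Theta$ is standard. Where $u>0$,
$$J(u)=u^{n+1}\det\big((-\log u)_{j\bar k}\big).$$
Consequently, for $h$ holomorphic and nowhere zero,
$$J_{h\Theta}\big(|h|^{2/(n+1)}u\big)=J_\Theta(u),\qquad \sigma_{F,h\Theta}=|h|^{2n/(n+1)}\,\sigma_{F,\Theta}.\tag{7}$$

Take $n=3$ and $\Theta=dZ_1\wedge dZ_2\wedge dZ_3$. Then $J_\Theta(\cos r)=(\sin r/r)^2$, which is constant on the boundary. So $\sigma_{F,\Theta}$ is a constant multiple of $\sigma_0$. The standard volume form of $\mathbb C^3$ is $z_1z_2z_3\,\Theta$. By (7), $\sigma_F$ is a constant multiple of
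$$|z_1z_2z_3|^{3/2}\sigma_0=\sigma_{(3/4,\,3/4,\,3/4)}.$$
This completes the proof of Theorem A. ∎

## 4. Hartogs domains over affine quadrics

Let $Q^d=\{z\in\mathbb C^{d+1}:\sum z_j^2=1\}$. Give it the volume form $\Theta$ obtained by contracting $dz_1\wedge\dots\wedge dz_{d+1}$ with the Euler field. Define $r\ge0$ on $Q^d$ by $|z|^2=\cosh r$. An even real-analytic function of $r$ is real-analytic on $Q^d$.

We recall the computation of radial Hessians (compare [S]). Under $SO(d+1)$, every point is equivalent to some $z=(\cosh\frac r2,\ i\sinh\frac r2,\ 0,\dots,0)$. At this point take the tangent frame
$$e_1=(\sinh\tfrac r2,\ i\cosh\tfrac r2,\ 0,\dots,0),\qquad e_j=\partial/\partial z_{j+1}\quad(2\le j\le d).$$
It satisfies $|\Theta(e_1,\dots,e_d)|=1$. In this frame,
$$\partial|z|^2=(\sinh r,0,\dots,0),\qquad \partial\bar\partial|z|^2=\operatorname{diag}(\cosh r,1,\dots,1).$$
So a function $F(r)$ satisfies
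$$\partial F=(F',0,\dots,0),\qquad \partial\bar\partial F=\operatorname{diag}\Big(F'',\frac{F'}{\sinh r},\dots,\frac{F'}{\sinh r}\Big).\tag{8}$$

**Lemma 2.** *Let $d\in\{3,5\}$, $m\ge0$ and $n=d+m$. Let $f$ be even and real-analytic near $[-R,R]$, with $f(R)=0$ and $f'(R)<0$. Assume that $f>0$ and $(\log f)''<0$ on $[0,R)$. Put*
$$G_f=\{(z,w)\in Q^d\times\mathbb C^m:\ r<R,\ |w|^2<f(r)\}.$$

*(a) $G_f$ is relatively compact, simply connected and strictly pseudoconvex. Its boundary is real-analytic, nowhere spherical, and diffeomorphic to the sphere bundle of $TS^d\oplus\mathbb C^m$.*

*(b) If $m\ge1$, a neighbourhood of $\overline{G}_f$ is biholomorphic to an open subset of $\mathbb C^n$.*

*Proof.* (a) The function $f(r)-|w|^2$ is a real-analytic defining function. Put $F=-\log f$. Then $F''>0$, and $F'>0$ for $r>0$.

At a boundary point with $w\ne0$, consider $\log|w|^2+F$. By (8), its complex Hessian is semipositive. Its kernel is the radial $w$-direction, which is transverse to the complex tangent space.

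At a boundary point with $w=0$, the complex tangent space is spanned by $e_2,\dots,e_d$ and $\mathbb C^m$. By (8), the complex Hessian of $|w|^2-f$ is positive there. So $G_f$ is strictly pseudoconvex.

The map $z=X+iY\mapsto(X/|X|,Y)$ identifies $Q^d$ with $TS^d$, and $\cosh r=1+2|Y|^2$. Since $f$ is decreasing, $\overline G_f$ is a disc bundle in $TS^d\oplus\mathbb C^m$. Its boundary $M$ is a sphere bundle whose fibres have dimension at least $2$. Hence $G_f$ and $M$ are simply connected. Since $d$ is odd, the sphere bundle has a section, so $\pi_d(M)\ne0$.

Suppose an open subset of $M$ were spherical. By analyticity the Chern–Moser tensor would vanish everywhere, so $M$ would be spherical [CM]. Since $M$ is simply connected, it would have a developing map $M\to S^{2n-1}$ [BS]. Since $M$ is compact, this map would be a covering, and hence a diffeomorphism. This contradicts $\pi_d(M)\neq0$.

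(b) Define
$$\Phi(z,w)=(e^{\varepsilon w_1}z,\ w_2,\dots,w_m)\in\mathbb C^{d+1}\times\mathbb C^{m-1}=\mathbb C^n .$$
It pulls the standard volume form back to $\pm\varepsilon e^{(d+1)\varepsilon w_1}\,\Theta\wedge dw$, so it is a local biholomorphism. The squares of its first $d+1$ components sum to $e^{2\varepsilon w_1}$. On $\{\varepsilon|w_1|<1\}$ this determines $w_1$, so $\Phi$ is injective there. For small $\varepsilon>0$, this set contains $\overline G_f$. ∎

## 5. Proof of Theorem B

Fix $a>0$. Apply Lemma 2 with $d=3$, $f(r)=\cos ar$ and $R=\pi/(2a)$. Put
$$\rho=\cos ar-|w|^2,\qquad d\sigma=\frac{\sin ar}{\sinh r}\,\delta(\rho)\,dV,$$
where $dV$ is the measure defined by $\Theta\wedge dw$.

Identify $Q^3$ with $SL_2(\mathbb C)$ by
$$g=\begin{pmatrix}z_1+iz_2&z_3+iz_4\\-z_3+iz_4&z_1-iz_2\end{pmatrix}.$$
The eigenvalues of $g^*g$ are $e^{\pm r}$. The form $\Theta$ defines a Haar measure, whose radial part is a constant times $\sinh^2r\,dr$.

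Let $\tau_k$ be the irreducible holomorphic representation of dimension $k\ge1$, written in a basis in which $SU(2)$ acts unitarily. Then
$$\sum_{i,j}|\tau_k(g)_{ij}|^2=\operatorname{tr}\tau_k(g^*g)=\frac{\sinh kr}{\sinh r}.$$

The group $SU(2)\times SU(2)\times T^m$ preserves $G_f$ and $\sigma$. A holomorphic function of $g$ is determined by its restriction to $SU(2)$. So, by the Peter–Weyl theorem, the functions $\tau_k(g)_{ij}w^\beta$ span a dense subspace of the Hardy space. By Schur's lemma they are orthogonal, and their norms do not depend on $i,j$.

Put $\ell=|\beta|+m$. For $m\ge1$, the computation of §3.2 gives
$$\|\tau_k(g)_{ij}w^\beta\|^2=\frac{c_1\,\beta!}{k^2(\ell-1)!}\int_0^R\sinh(kr)\sin(ar)\cos^{\ell-1}(ar)\,dr=\frac{c_2\,\beta!}{k\,\ell!}\,I_\ell(k/a).$$
Here and below the $c_i$ are positive constants depending only on $a$ and $m$. For $m=0$ the squared norm is a constant times $k^{-2}\sinh kR$, so the last expression is again valid.

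Put $r_\nu=r+2\pi i\nu$. Poisson summation and (1) give
$$\sum_{k\ge1}\frac{k\sinh kr}{I_\ell(k/a)}=\frac12\frac d{dr}\sum_{k\in\mathbb Z}\frac{e^{kr}}{I_\ell(k/a)}=\frac{a^2(\ell+1)(\ell+2)}2\sum_{\nu\in\mathbb Z}\frac{\sin ar_\nu}{\cos^{\ell+3}ar_\nu}.$$
We have $|\cos ar_\nu|^2=\cos^2ar+\sinh^2(2\pi a\nu)$. So we may sum over $\beta$ using (2), with absolute convergence, and obtain
$$S=\frac{c_3}{\sinh r}\sum_{\nu\in\mathbb Z}\frac{\sin ar_\nu}{(\cos ar_\nu-|w|^2)^n}.$$

The sum over $\nu\ne0$ is holomorphic in $(r,t)$, where $t=|w|^2$, near the set $\{-R\le r\le R,\ 0\le t\le\cos ar\}$. It is odd in $r$, so its quotient by $\sinh r$ is even and holomorphic there. Hence
$$S=c_3\,\frac{\sin ar}{\sinh r}\,\rho^{-n}+(\text{a function real-analytic near }\overline G_f).$$
For $n\ge4$, transport $G_f$ and $\sigma$ to $\mathbb C^n$ by Lemma 2(b).

For $n=3$, we use the theorem of Ahern and Rudin [AR] that $S^3$ has a polynomial totally real embedding in $\mathbb C^3$. Its complexification is a biholomorphism $\Phi$ from a neighbourhood of $S^3=\{r=0\}$ in $Q^3$ onto an open subset of $\mathbb C^3$. For $a$ large, this neighbourhood contains $\overline G_f$.

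Write $h\Theta$ for the pullback of the standard volume form. The boundary of $G_f$ is homogeneous under $SO(4)$, so $\sigma$ is a constant multiple of $\sigma_{F,\Theta}$. By (7), Fefferman's measure on $\partial\Phi(G_f)$ pulls back to a constant multiple of $|h^{3/4}|^2\sigma$. The root $h^{3/4}$ exists because $\overline G_f$ is simply connected.

Multiplication by $h^{3/4}$ identifies the two Hardy spaces. So the invariant Szegő kernel of $\Phi(G_f)$ pulls back to a constant multiple of $|h|^{-3/2}S$, and it has no logarithmic term.

The remaining assertions follow from Lemma 2(a) and the triviality of $TS^3$. ∎

## 6. Proof of Theorem C

By (8), a radial function $f=e^{-F}$ on $Q^5$ satisfies $J_\Theta(f)=1$ if and only if
$$F''\,(F')^4=e^{6F}\sinh^4r.\tag{9}$$
We first solve (9) on a tube of any radius. We then choose the radius so that $f$ is analytic at the boundary.

### 6.1. Existence for every radius

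**Lemma 3.** *For every $R>0$, equation (9) has an even real-analytic solution on $(-R,R)$ with $F''>0$. As $r\to R$, it satisfies $F\to\infty$ and $(F')^6e^{-6F}\to\sinh^4R$.*

*Proof.* Given $c\in\mathbb R$, consider
$$F(r)=c+\int_0^r t\left(5\int_0^1e^{6F(st)}\Big(\frac{\sinh st}{t}\Big)^4ds\right)^{1/5}dt.$$
On a small disc, the right side is a contraction on the even holomorphic functions uniformly close to $c$. Its fixed point solves (9), has $F(0)=c$ and $F''(0)=e^{6c/5}$, and depends continuously on $c$.

For $r>0$ we have $F'>0$, so (9) is a regular differential equation and $F''>0$. Continue the solution to its maximal interval $[0,R(c))$.

Equation (9) implies $((F')^6)'=(e^{6F})'\sinh^4r$. Hence, for $0<r_0\le r<R(c)$,
$$\big(e^{6F(r)}-e^{6F(r_0)}\big)\sinh^4r_0\ \le\ F'(r)^6\ \le\ e^{6F(r)}\sinh^4r.\tag{10}$$
Integrating the first inequality gives
$$R(c)\le r_0+Ce^{-F(r_0)}(\sinh r_0)^{-2/3},\qquad C=\int_0^\infty(e^{6t}-1)^{-1/6}dt<\infty.\tag{11}$$
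So $R(c)$ is finite. Moreover $F\to\infty$ at $R(c)$, since otherwise $F'$ would be bounded by (10) and the solution would continue. The limit of $(F')^6e^{-6F}$ follows from (10), by letting first $r$ and then $r_0$ tend to $R(c)$.

It remains to show that $R(c)$ takes every positive value. It is lower semicontinuous, by continuous dependence on initial data. It is upper semicontinuous, by (11) with $r_0$ close to $R(c)$. Since $F\ge c$, (11) also shows that $R(c)\to0$ as $c\to+\infty$. Finally, the second inequality in (10) gives
$$e^{-c}\le\int_0^{R(c)}(\sinh r)^{2/3}\,dr,$$
so $R(c)\to\infty$ as $c\to-\infty$. ∎

### 6.2. The special radius

**Proposition 4.** *If $\cosh^2R=125/2$, then $f=e^{-F}$ extends real-analytically across $r=R$, with a simple zero there.*

*Proof.* **Step 1: a first-order system.** Put
$$q=\frac1{F'},\qquad A=\frac{F''}{(F')^2}=\frac{e^{6F}\sinh^4r}{(F')^6},\qquad v=\coth r.$$
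Then $dq/dr=-A<0$, so we may use $q$ as the independent variable. By Lemma 3, as $r\to R$ we have $q\to0$, $A\to1$ and $v\to x:=\coth R$.

Differentiation gives $d(\log A)/dr=6(1-A)/q+4v$ and $dv/dr=1-v^2$. With a dot denoting $d/dq$, this becomes
$$q\dot A=6(A-1)-4qv,\qquad A\dot v=v^2-1.\tag{12}$$

**Step 2: an approximate solution.** For any $v_0,\dots,v_4$, the polynomials
$$\hat v=\sum_{k=0}^4v_kq^k,\qquad \hat A=1+\tfrac45v_0q+v_1q^2+\tfrac43v_2q^3+2v_3q^4+4v_4q^5$$
satisfy the first equation of (12) exactly. The first five coefficients of $\hat A\,\dot{\hat v}-\hat v^2+1$ are
$$\begin{aligned}
q^0:&\quad v_1-v_0^2+1,\\
q^1:&\quad 2v_2-\tfrac65v_0v_1,\\
q^2:&\quad 3v_3-\tfrac25v_0v_2,\\
q^3:&\quad 4v_4+\tfrac25v_0v_3+\tfrac43v_1v_2,\\
q^4:&\quad \tfrac65v_0v_4+3v_1v_3+\tfrac53v_2^2 .
\end{aligned}$$
Put $b=x^2-1=1/\sinh^2R$. The first four vanish for
$$v_0=x,\quad v_1=b,\quad v_2=\tfrac35xb,\quad v_3=\tfrac2{25}x^2b,\quad v_4=-\tfrac1{125}x^3b-\tfrac15xb^2.$$
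The coefficient of $q^4$ is then
$$\tfrac3{625}\,x^2b\,(125b-2x^2)=\tfrac3{625}\,x^2b^2\,(125-2\cosh^2R).$$
This is zero by our choice of $R$. So $(\hat A,\hat v)$ satisfies the second equation of (12) up to $O(q^5)$.

**Step 3: the error is $O(q^6)$.** Put $\alpha=A-\hat A$ and $\eta=v-\hat v$. Both tend to $0$ as $q\to0^+$. By Step 2,
$$\frac d{dq}\big(q^{-6}\alpha\big)=-4q^{-6}\eta,\qquad \dot\eta=q^5g_0(q)+\alpha\,g_1(q,\alpha,\eta)+\eta\,g_2(q,\alpha,\eta),\tag{13}$$
where $g_0,g_1,g_2$ are holomorphic near the origin.

Suppose that $\alpha,\eta=O(q^k)$ for some integer $0\le k\le5$. The second equation gives $\eta=O(q^{k+1})$. The first then gives $\frac d{dq}(q^{-6}\alpha)=O(q^{k-5})$, and hence $\alpha=O(q^{k+1})$.

By induction from $k=0$, the functions $B=q^{-6}\alpha$ and $V=q^{-6}\eta$ are bounded near $0$. Since $\dot B=-4V$, the function $B$ has a limit $B_0$ at $0$.

**Step 4: the error is analytic.** Integrating (13) gives
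$$B(q)=B_0-4q\int_0^1V(tq)\,dt,\qquad V(q)=\int_0^1t^5\Big[g_0(tq)+tq\,H\big(tq,B(tq),V(tq)\big)\Big]dt,$$
where
$$H(s,B,V)=B\,g_1(s,s^6B,s^6V)+V\,g_2(s,s^6B,s^6V).$$

Fix a large constant $N$. For small $\varepsilon$, the right sides map the sup-norm ball of radius $N$ into itself, with Lipschitz constant $O(\varepsilon)$. This holds both for bounded continuous functions on $(0,\varepsilon)$ and for bounded holomorphic functions on $\{|q|<\varepsilon\}$.

The holomorphic fixed point restricts to a fixed point on $(0,\varepsilon)$. By uniqueness, this restriction is $(B,V)$. So $A$ extends holomorphically to $q=0$.

**Step 5: conclusion.** We have $r=R-\int_0^q ds/A(s)$ and $A(0)=1$. So $q$ is an analytic function of $r$ near $R$, with a simple zero at $R$. The definition of $A$ gives
$$f=q\,\big(A^{-1}\sinh^4r\big)^{1/6},$$
and the proposition follows. ∎

### 6.3. Passage to $\mathbb C^n$

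Let $n=5+m$ with $m\ge1$, and let $f$ be as in Proposition 4. It satisfies the hypotheses of Lemma 2. The function $U=f(r)-|w|^2$ is a real-analytic defining function for $G_f$.

In coordinates in which $\Theta\wedge dw$ is standard, the matrix defining $J(U)$ is
$$\begin{pmatrix}f-|w|^2&f_{\bar k}&-w^{T}\\ f_j&f_{j\bar k}&0\\ -\bar w&0&-I_m\end{pmatrix}.$$
The Schur complement of the block $-I_m$ is the matrix defining $J(f)$. Therefore $J_{\Theta\wedge dw}(U)=J_\Theta(f)=1$.

Let $\Phi$ be the embedding of Lemma 2(b), and put $\Omega=\Phi(G_f)\subset\mathbb C^n$. Write $h\,\Theta\wedge dw$ for the pullback of the standard volume form. By (7), the function
$$u=\big(|h|^{2/(n+1)}U\big)\circ\Phi^{-1}$$
satisfies $J(u)=1$. It is real-analytic near $\overline\Omega$ and is a defining function for $\Omega$.

The complex Hessian of $-\log u$ has determinant $u^{-n-1}\neq0$, and it is semipositive at a maximum point of $u$. Since $\Omega$ is connected, it is positive definite everywhere. The resulting metric is complete, because $u$ is a defining function of a strictly pseudoconvex domain. Hence $u$ is the Cheng–Yau solution.

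By Lemma 2(a), $\Omega$ is bounded, simply connected and strictly pseudoconvex, and its boundary is nowhere spherical. This proves Theorem C. ∎
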